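\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\ii}{\mathrm i}
\newcommand{\dd}{\mathrm d}
\newcommand{\e}{\varepsilon}
\newcommand{\id}{\mathrm{id}}
\newcommand{\cN}{\mathcal N}
\newcommand{\cL}{\mathcal L}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\av}[1]{\left\langle #1\right\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

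\title{Rigidity of eigenvalues of random matrices with arbitrary correlations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $H$ be an $N$ by $N$ Hermitian matrix with jointly Gaussian entries of arbitrary mean and covariance, and let $v^2$ be the operator norm of the covariance matrix of the entries. We prove that with high probability every eigenvalue of $H$ lies within $Cv\sqrt{\log N}$ of its classical location, as determined by the matrix Dyson equation. The constant $C$ is universal. We assume no decay of correlations, no lower bound on the variances and no regularity of the density of states, and in this generality the bound is optimal. It follows from a dimension-free estimate for the expected eigenvalue distribution. We also prove a version for sums of independent bounded matrices. In particular, every eigenvalue of a random graph with independent edges is within $C\log N$ of its classical location, whatever the edge probabilities.
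\end{abstract}

\section{Introduction}

The eigenvalues of a large random matrix are expected to be rigid: the $k$-th eigenvalue should stay close to the $k$-th quantile of a deterministic measure that depends only on the mean and covariance of the entries. For generalized Wigner matrices this was proved in \cite{EYY}. For a matrix $H$ with correlated entries, the measure is obtained from the matrix Dyson equation
\begin{equation}\label{eq:intro}
M^{-1}=\E H-z-\Xi(M),\qquad \Xi(X)=\E\big[(H-\E H)X(H-\E H)\big].
\end{equation}
Che \cite{Che} and Ajanki, Erd\H{o}s and Kr\"uger \cite{AEK19} showed that the whole matrix $(H-z)^{-1}$ follows the solution $M$ down to the optimal scale in the bulk. This was extended to slowly decaying correlations \cite{EKS}, to the edges \cite{AEKS} and to the cusps \cite{EHR}.

These works concern mean-field models. The correlations are assumed to decay, and $\Xi$ is assumed to be flat, which forces all entries to have variance of order $N^{-1}$. Flatness is used to bound the inverse of the linearization of \eqref{eq:intro}. It can be dispensed with for certain block models \cite{AEKN,GHW}, but no useful bound on this inverse near the real axis holds for a general covariance.

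A second line of work makes no structural assumption. Its estimates depend on $\sigma^2=\norm{\Xi(I)}$ and on the norm $v^2$ of the $N^2\times N^2$ covariance matrix of the entries. For every Gaussian $H$, Bandeira, Boedihardjo and van Handel \cite{BBvH} and Bandeira, Cipolloni, Schr\"oder and van Handel \cite{BCSvH} proved that the spectrum is within Hausdorff distance $C(v\sigma)^{1/2}(\log N)^{3/4}$ of the support of the deterministic measure. Sums of independent matrices were treated in \cite{BvH}; see \cite{Tro26,BKNPW} for more recent bounds on extreme eigenvalues and norms. Such results do not locate the $k$-th eigenvalue. If the support is an interval, for instance, they say nothing about where in it the median eigenvalue lies. The estimates of \cite{BBvH} for smooth linear statistics do see the interior of the spectrum, but they count eigenvalues with an error proportional to $N$, and so give no information on individual eigenvalues where the density is small.

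In this article we prove rigidity for all Gaussian matrices. With high probability every eigenvalue is within $Cv\sqrt{\log N}$ of its classical location. The bound holds simultaneously in the bulk, at all edges and singularities, and for outliers. It does not involve $\sigma$ or $\E H$, and it is attained. To our knowledge no bound for all ordered eigenvalues was previously available in this generality.

We take from \cite{Che} the idea of describing a correlated matrix by the full matrix equation \eqref{eq:intro}, viewed as a fixed point problem for a strict contraction of the matrix upper half-plane (see also \cite{HRS}). The contraction property uses nothing but the positivity of $\Xi$. It therefore applies to all the conditional laws that arise when $H$ is revealed gradually. The equation attaches to a mean $B$ and a covariance $S$ a predicted number $\cN(B,S)$ of negative eigenvalues. The prediction would be exact on average if $\cN(B,t\Xi)$ solved the heat equation associated with $\Xi$. It does not, and the defect contains the inverse of the linearization of \eqref{eq:intro}, which we cannot bound.

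Three observations get around this. 1) The inverse is explicit on certain non-Hermitian directions which are close to the directions of the noise. The second derivatives of $\cN$ along their real and imaginary parts add up \emph{exactly} to the term required by the heat equation (Lemma \ref{lem:cancel}). The price is an auxiliary Hermitian perturbation $Y$ of the matrix. 2) The increments of $Y$ are of size $v$, but only in a norm weighted by $\im M$ (Lemma \ref{lem:response}). 3) If $Y$ is optimized against the penalty $\tr e^{\beta Y}$, then $\im M$ is proportional to $e^{\beta Y}$. This is precisely the weight needed to control the penalty, and a maximum principle concludes the proof.

Several ingredients have precedents. The gradual exchange of free for classical randomness appears in \cite{WLZ}, and is related to the method of characteristics \cite{vSW}. Regularized potentials for the extreme edge of the deterministic spectrum are used in matrix discrepancy in \cite{Kat}. Lemma \ref{lem:cross} is a variant of the bound on crossings in \cite{BBvH}, which builds on \cite{Tro18}. Doubling the variables in a maximum principle is standard for viscosity solutions \cite{CIL}.

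Our bound is optimal over the class of all covariances, not for each model. In the bulk of a flat model $v$ is of order $N^{-1/2}$, and the works cited above reach the finer scale $N^{-1+\e}$. We make no claim about local statistics. For non-Gaussian matrices we obtain $\log N$ in place of $\sqrt{\log N}$, with a worst-case version of $v$.

Section \ref{sec:def} contains the definitions and the results. In Section \ref{sec:sce} we study the self-consistent equation and the functional $\cN$. Section \ref{sec:second} proves the cancellation and the weighted estimate. The Gaussian theorems are proved in Section \ref{sec:gauss}, and the theorem on independent sums in Section \ref{sec:sums}.

\section{Definition and main results}\label{sec:def}

\subsection{Definition of the model}

All matrices are $N\times N$, and scalars stand for multiples of the identity. We write $\tr$ for the unnormalized trace, $\norm{\cdot}$ for the operator norm and $\norm{\cdot}_2$ for the Hilbert--Schmidt norm. We set $\re X=\frac12(X+X^*)$ and $\im X=\frac1{2\ii}(X-X^*)$.

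Let $H$ be a random Hermitian matrix with square integrable entries, mean $A_0$ and eigenvalues $\lambda_1\le\dots\le\lambda_N$. Real symmetric matrices are a special case. Define $\Xi$ by \eqref{eq:intro} and let
\[
v^2=\sup_{X\in\C^{N\times N},\ \norm X_2\le1}\E\,\big|\tr X(H-A_0)\big|^2 .
\]
This is the operator norm of the covariance matrix of the entries. We assume $v>0$. If the real and imaginary parts of the entries are jointly Gaussian, we call $H$ Gaussian. We can then write
\begin{equation}\label{eq:model}
H=A_0+\sum_{\alpha=1}^d g_\alpha A_\alpha ,
\end{equation}
with deterministic Hermitian $A_\alpha$ and independent standard real Gaussians $g_\alpha$.

\begin{definition}
A \textbf{covariance map} is a map $S(X)=\sum_\alpha B_\alpha XB_\alpha$, where $(B_\alpha)$ is a finite family of Hermitian matrices. The family is \textbf{$\delta$-bounded} if
\begin{equation}\label{eq:bounded}
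\sum_\alpha|\tr B_\alpha X|^2\le\delta^2\norm X_2^2\qquad\text{for all }X\in\C^{N\times N}.
\end{equation}
\end{definition}

By duality, \eqref{eq:bounded} is equivalent to
\begin{equation}\label{eq:dual}
\Big\lVert\sum_\alpha c_\alpha B_\alpha\Big\rVert_2^2\le\delta^2\sum_\alpha|c_\alpha|^2\qquad\text{for all }c_\alpha\in\C .
\end{equation}
The map $\Xi$ is always a covariance map, and so is the identity map $\id$. In \eqref{eq:model} the family $(A_\alpha)_{\alpha\ge1}$ is $v$-bounded and $\Xi(X)=\sum_{\alpha\ge1}A_\alpha XA_\alpha$. Every covariance map preserves positivity and satisfies
\begin{equation}\label{eq:sym}
S(X^*)=S(X)^*,\qquad \tr XS(X')=\tr S(X)X'.
\end{equation}

\subsection{The self-consistent equation}

We use the following known facts \cite{HRS}, \cite[Proposition 2.1]{AEK19}. For every Hermitian $A_0$, every covariance map $\Xi$ and every $z$ with $\im z>0$, the equation
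\begin{equation}\label{eq:mde}
M^{-1}=A_0-z-\Xi(M)
\end{equation}
has a unique solution $M(z)$ with $\im M(z)>0$. There is a compactly supported probability measure $\mu$ on $\R$ such that
\[
m(z):=\frac1N\tr M(z)=\int\frac{\mu(\dd x)}{x-z}.
\]
It is the spectral distribution of the free model of \cite{BBvH}, although we do not use this. By uniqueness, replacing $H$ by $-H$ reflects $\mu$.

\begin{definition}
The counting functions are $n_H(x)=\#\{k:\lambda_k\le x\}$ and $n(x)=N\mu((-\infty,x])$. The $k$-th \textbf{classical location} and its left companion are
\[
\gamma_k=\inf\{x:n(x)\ge k\},\qquad\gamma_k^-=\inf\{x:n(x)>k-1\}.
\]
We set $\Delta=\max_{1\le k\le N}\max\{|\lambda_k-\gamma_k|,|\lambda_k-\gamma_k^-|\}$.
\end{definition}

The monotone coupling of the empirical measure with $\mu$ matches $\lambda_k$ with mass $1/N$ lying in $[\gamma_k^-,\gamma_k]$. Thus $\Delta$ is the $\infty$-Wasserstein distance between the two measures.

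\subsection{Main results}

Our main theorem locates all eigenvalues of an arbitrary Gaussian matrix.

\begin{theorem}[Rigidity]\label{thm:rigidity}
Let $H$ be Gaussian. For every $t\ge0$,
\[
\P\Big[\Delta>v\big(6\sqrt{\log 2N}+11+t\big)\Big]\le e^{-t^2/2}.
\]
\end{theorem}

\begin{remark}
The order $v\sqrt{\log N}$ cannot be improved, even away from the extreme indices. Let $H$ be diagonal with entries $Lk+vg_k$ and $L$ very large. Then $\mu$ is an average of semicircle laws of radius $2v$ centered at the points $Lk$, and with high probability $|\lambda_k-\gamma_k|\ge v|g_k|-2v$ for all $k$. The power of $v$ cannot be improved for mean-field models either: the outlier of a rank-one deformation of the GOE fluctuates on the scale $N^{-1/2}$.
\end{remark}

\begin{remark}\label{rem:examples}
The Schur test gives $v^2\le\max_{ij}\sum_{kl}|\mathrm{Cov}(H_{ij},H_{kl})|$. If the variances are at most $N^{-1}$ and the correlations have range $K\ge1$, then $v\le CKN^{-1/2}$; the Lipschitz and positivity assumptions of \cite{Che} play no role. If the covariances are at most $N^{-1}(1+\text{distance})^{-s}$ with $1<s<2$, the distance being taken up to transposition, then $v\le C_sN^{(1-s)/2}$. Such correlations need not be summable. For independent entries with variances at most $W^{-1}$, as in a band matrix on any graph, $v\le(2/W)^{1/2}$.
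\end{remark}

Theorem \ref{thm:rigidity} is deduced from an estimate for the expected counting function. After division by $N$, this estimate does not involve the dimension.

\begin{theorem}[The counting function]\label{thm:count}
Let $H$ be Gaussian. For all $x\in\R$ and $r>0$,
\[
n(x-4v-r)-Ne^{-r^2/(8v^2)}\le\E\,n_H(x)\le n(x+4v+r)+Ne^{-r^2/(8v^2)}.
\]
\end{theorem}

Rigidity implies a local law at every energy.

\begin{corollary}[The local law]\label{cor:local}
Let $H$ be Gaussian, $t\ge0$ and $\eta_*=v(6\sqrt{\log2N}+11+t)$. The following statements hold simultaneously with probability at least $1-e^{-t^2/2}$.
\begin{enumerate}
\item For all $z$ with $\im z\ge\eta_*$,
\[
\Big|\frac1N\tr(H-z)^{-1}-m(z)\Big|\le\frac{2\eta_*}{\im z}\,\im m(z).
\]
\item For all $a\le b$,
\[
N\mu([a+\eta_*,b-\eta_*])\le\#\{k:\lambda_k\in[a,b]\}\le N\mu([a-\eta_*,b+\eta_*]).
\]
\end{enumerate}
\end{corollary}

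In particular, if $a$ and $b$ are farther than $\eta_*$ from $\supp\mu$, then $[a,b]$ contains exactly $N\mu([a,b])$ eigenvalues. The second statement also bounds the Hausdorff distance between the spectrum and $\supp\mu$ by $\eta_*$. The order $v\sqrt{\log N}$ is smaller than the error $(v\sigma)^{1/2}(\log N)^{3/4}$ of \cite{BCSvH} whenever the latter is below $\sigma$.

Our last result removes the Gaussian assumption.

\begin{theorem}[Sums of independent matrices]\label{thm:sums}
Let $H=A_0+\sum_{i=1}^dH_i$, where the $H_i$ are independent centered Hermitian matrices. Suppose that the family $(H_i'-H_i'')_{1\le i\le d}$ is $w$-bounded for every choice of $H_i',H_i''$ in the support of the law of $H_i$. Then for every $t\ge0$,
\[
\P\big[\Delta>Cw(\log2N+t)\big]\le e^{-t},
\]
where $C$ is a universal constant.
\end{theorem}

\begin{remark}
For the adjacency matrix of a random graph with independent edges one can take $w=\sqrt2$, for any edge probabilities. For the series \eqref{eq:model} with independent random signs in place of the $g_\alpha$ one can take $w=2v$. If the entries on and above the diagonal are bounded by $R$ and split into independent groups of size at most $K$, with any dependence inside a group, one can take $w=\sqrt{8K}\,R$.
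\end{remark}

\section{Analysis of the self-consistent equation}\label{sec:sce}

We fix $\eta>0$. Its only purpose is to make all quantities smooth, and it will eventually tend to zero. For a Hermitian $B$ and a covariance map $S$, let $M=M(B,S)$ be the solution of
\begin{equation}\label{eq:sce}
M^{-1}=B-\ii\eta-S(M),\qquad\rho:=\im M>0.
\end{equation}

\subsection{A priori bounds and stability}

The next lemma shows in particular that adding $\delta^2\id$ to the covariance bounds $M$ uniformly in $\eta$.

\begin{lemma}\label{lem:ward}
We have $\norm M\le\eta^{-1}$ and, for $K\in\{M,M^*\}$,
\begin{equation}\label{eq:ward}
\rho=K(\eta+S(\rho))K^*,\qquad\tr\rho S(K^*K)\le\tr\rho .
\end{equation}
If $S=S_0+\delta^2\id$ for a covariance map $S_0$ and $\delta>0$, then
\begin{equation}\label{eq:delta}
\delta^2K\rho K^*\le\rho,\qquad\norm M\le\delta^{-1}.
\end{equation}
\end{lemma}

\begin{proof}
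Equation \eqref{eq:sce} gives $-\im M^{-1}=\eta+S(\rho)\ge\eta$, hence $\norm M\le\eta^{-1}$. Conjugating this identity by $K$ gives the first part of \eqref{eq:ward}. The second part follows by taking the trace and using \eqref{eq:sym}. If $S=S_0+\delta^2\id$, then $S(\rho)\ge\delta^2\rho$, so $\delta^2K\rho K^*\le\rho$. Equivalently, $\norm{\rho^{-1/2}K\rho^{1/2}}\le\delta^{-1}$. The matrix $M^*M$ is similar to $(\rho^{-1/2}M^*\rho^{1/2})(\rho^{-1/2}M\rho^{1/2})$, so its spectral radius is at most $\delta^{-2}$.
\end{proof}

The linearization of \eqref{eq:sce} is the operator
\[
\cL X=M^{-1}XM^{-1}-S(X).
\]
It is symmetric for the bilinear form $\tr XX'$. The following lemma is an infinitesimal form of the contraction property in \cite[Section 4.1]{Che}.

\begin{lemma}\label{lem:stable}
The operator $\cL$ is invertible, and $M(B,S)$ is locally the restriction of a real analytic function of $(B,S)$.
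\end{lemma}

\begin{proof}
Let $S(X)=\sum_\alpha B_\alpha XB_\alpha$ and suppose $\cL X=0$. Then $\hat X=\rho^{-1/2}X\rho^{-1/2}$ satisfies
\[
\hat X=\sum_\alpha P_\alpha\hat XQ_\alpha,\qquad P_\alpha=\rho^{-1/2}MB_\alpha\rho^{1/2},\quad Q_\alpha=\rho^{1/2}B_\alpha M\rho^{-1/2}.
\]
By \eqref{eq:ward}, both $\sum_\alpha P_\alpha P_\alpha^*$ and $\sum_\alpha Q_\alpha^*Q_\alpha$ have norm strictly less than $1$. The Cauchy--Schwarz inequality
$\norm{\hat X}\le\norm{\sum P_\alpha P_\alpha^*}^{1/2}\norm{\hat X}\norm{\sum Q_\alpha^*Q_\alpha}^{1/2}$
forces $X=0$. The second claim follows from the implicit function theorem and the uniqueness of the solution with positive imaginary part.
\end{proof}

We will never need a bound on $\cL^{-1}$.

\subsection{The counting functional}

The eigenvalues of $M$ lie in the upper half-plane, so the principal branch of $\log M$ is well defined. We use the imaginary part of the standard variational expression for the log-determinant.

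\begin{definition}
With $M=M(B,S)$, let
\begin{equation}\label{eq:N}
\cN(B,S)=\frac1\pi\im\Big[\tr\log M-\tr(B-\ii\eta)M+\frac12\tr MS(M)\Big].
\end{equation}
\end{definition}

\begin{lemma}\label{lem:deriv}
Consider a curve $s\mapsto(B+s\dot B,S_s)$, where $\dot B$ is Hermitian and $S_s$ is a smooth curve of covariance maps with value $S$ and derivatives $\dot S,\ddot S$ at $s=0$. Put $T=\dot B-\dot S(M)$. The derivatives of $\cN$ along the curve at $s=0$ are
\begin{align}
\pi\cN'&=-\tr\rho\dot B+\tr\rho\,\dot S(\re M),\label{eq:first}\\
\pi\cN''&=\im\tr T\cL^{-1}T+\tfrac12\im\tr M\ddot S(M).\label{eq:secondder}
\end{align}
\end{lemma}

\begin{proof}
Equation \eqref{eq:sce} says that the bracket in \eqref{eq:N} is stationary in $M$. Hence
\[
\pi\cN'=\im\big[-\tr\dot BM+\tfrac12\tr M\dot S(M)\big],
\]
which is \eqref{eq:first} because $\dot S$ satisfies \eqref{eq:sym}. Differentiating once more gives $\pi\cN''=\im[-\tr T\dot M+\frac12\tr M\ddot S(M)]$. Finally, differentiating \eqref{eq:sce} gives $\cL\dot M=-T$.
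\end{proof}

Let $f_\eta(y)=\frac12-\frac1\pi\arctan(y/\eta)$. This function decreases from $1$ to $0$ and approximates the indicator of the negative half-line.

\begin{lemma}\label{lem:N}
\begin{enumerate}
\item[(i)] $\cN(A_0-x,\Xi)=N\int f_\eta(y-x)\mu(\dd y)$ for all $x\in\R$. Since $A_0$ and $\Xi$ are arbitrary, $0\le\cN\le N$ always, and $\cN(B,0)=\tr f_\eta(B)$.
\item[(ii)] For $\delta>0$, $\ \cN(B+2\delta,S+\delta^2\id)\le\cN(B,S)\le\cN(B-2\delta,S+\delta^2\id)$.
\item[(iii)] If $Y$ is Hermitian with $j$ positive eigenvalues, then $\cN(B-Y,0)\le\cN(B,0)+j$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) By \eqref{eq:first}, both sides have $x$-derivative $\frac N\pi\im m(x+\ii\eta)$. As $x\to-\infty$, equation \eqref{eq:sce} and $\norm M\le\eta^{-1}$ give $|x|M\to I$. Since $\tr(B-\ii\eta)M=N+\tr MS(M)$, both sides tend to zero.

(ii) By \eqref{eq:first}, the $\delta$-derivative of $\pi\cN(B\mp2\delta,S+\delta^2\id)$ is $\pm2\tr\rho+2\delta\tr\rho\re M$. By \eqref{eq:delta} the second term is at most $2\tr\rho$ in absolute value. Now integrate from $\delta=0$.

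(iii) Weyl's inequality gives $\lambda_{k+j}(B-Y)\ge\lambda_k(B)$ for $k\le N-j$, and $f_\eta$ is decreasing with values in $[0,1]$.
\end{proof}

\subsection{The width of a classical location}

The measure $\mu$ cannot spread the mass of one eigenvalue over a long interval. This is a quantitative form of the quantization of band masses in \cite{AEK20}. The angles in the proof are those of the balanced polar decomposition of \cite{AEK19}.

\begin{lemma}\label{lem:width}
For every $k$ we have $0\le\gamma_k-\gamma_k^-\le2\pi v$.
\end{lemma}

\begin{proof}
Let $M=M(A_0-x,\Xi)$. Write $M=\rho^{1/2}(Q+\ii)\rho^{1/2}$, where $Q$ is Hermitian with eigenvalues $\cot\theta_a$, $\theta_a\in(0,\pi)$. Then
\[
\eta+\Xi(\rho)=-\im M^{-1}=\rho^{-1/2}(Q^2+1)^{-1}\rho^{-1/2}.
\]
Pairing this with $\rho$ and with $\re M$ gives
\[
\sum_a\sin^2\theta_a=\tr\rho(\eta+\Xi(\rho)),\qquad\sum_a\sin\theta_a\cos\theta_a=\tr(\re M)(\eta+\Xi(\rho)).
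\]
The argument of $\det M$ is $\sum_a\theta_a$ modulo $2\pi$. By \eqref{eq:sce} and \eqref{eq:N},
\[
\pi\cN=\im\tr\log M-\tr(\re M)\Xi(\rho)\equiv\sum_a(\theta_a-\sin\theta_a\cos\theta_a)+\eta\tr\re M\pmod{2\pi}.
\]
We have $0\le\theta-\sin\theta\cos\theta\le\frac\pi2\sin^2\theta$ on $[0,\frac\pi2]$. Indeed, the difference of the last two expressions vanishes at both endpoints, and its derivative $\sin\theta\,(\pi\cos\theta-2\sin\theta)$ is first positive and then negative. By symmetry, $\dist(\theta-\sin\theta\cos\theta,\pi\Z)\le\frac\pi2\sin^2\theta$ on $[0,\pi]$. Moreover, if $\rho$ has eigenvalues $\rho_a$ and orthonormal eigenvectors $u_a$, then
\[
\tr\rho\,\Xi(\rho)=\sum_{a,b}\rho_a\rho_b\,\E|u_a^*(H-A_0)u_b|^2\le v^2(\tr\rho)^2.
\]
It follows that
\[
\dist(\cN(A_0-x,\Xi),\Z)\le\tfrac12v^2(\tr\rho)^2+\eta|\tr M|.
\]
Let $\eta\to0$ at a point $x$ where $n$ is differentiable. Then $\cN\to n(x)$ and $\eta\tr M\to0$, and Fatou's theorem on Poisson integrals gives $\tr\rho\to\pi n'(x)$. Thus
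\[
\pi v\,n'(x)\ge\sqrt{2\dist(n(x),\Z)}\qquad\text{for almost every }x.
\]
Let $\phi(y)=\int_0^y(2\dist(s,\Z))^{-1/2}\dd s$. On $(\gamma_k^-,\gamma_k)$ we have $k-1<n<k$, so the nondecreasing function $\phi\circ n$ has derivative at least $(\pi v)^{-1}$ almost everywhere there. Its total increase on this interval is at most $\phi(k)-\phi(k-1)=2$.
\end{proof}

\section{Second variations}\label{sec:second}

\subsection{An exact cancellation}

Each second derivative of $\cN$ contains $\cL^{-1}$. The next lemma exhibits pairs of directions for which it disappears from the sum. In the Gaussian case we only need it with $\dot S=\ddot S=0$.

\begin{lemma}\label{lem:cancel}
Let $\xi$ be Hermitian, let $S_s$ be as in Lemma \ref{lem:deriv}, and put
\[
V=S(M\xi M)-\dot S(M).
\]
Let $\cN_1''$ and $\cN_2''$ be the second derivatives of $\cN$ at $s=0$ along the curves
\[
\big(B+s(\xi-\re V),\,S_s\big)\qquad\text{and}\qquad\big(B-s\im V,\,S\big).
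\]
Then
\[
\pi(\cN_1''+\cN_2'')=\im\tr M\xi M\xi+\tfrac12\im\tr M\ddot S(M)-2\re\tr\dot S(\rho)M\xi M.
\]
\end{lemma}

\begin{proof}
Put $W=M\xi M$ and $J=\im V$, so that $\cL W=\xi-S(W)$. On the first curve,
\[
T=\xi-\re V-\dot S(M)=\cL W+\ii J.
\]
On the second curve the corresponding matrix is $-J$. Since $\cL$ is symmetric,
\[
\tr(\cL W+\ii J)\cL^{-1}(\cL W+\ii J)+\tr J\cL^{-1}J=\tr(\cL W+2\ii J)W .
\]
Now $2\ii J=V-V^*=S(W)-S(W^*)-2\ii\dot S(\rho)$. The right hand side therefore equals
\[
\tr\xi W-\tr S(W^*)W-2\ii\tr\dot S(\rho)W.
\]
The middle term is real by \eqref{eq:sym}. Taking imaginary parts and using \eqref{eq:secondder} proves the lemma.
\end{proof}

\subsection{The size of the correction}

We now show that $V$ is small in the norm weighted by $\rho$. The reason is that the two summation indices in $\sum_\alpha\norm{S(MB_\alpha M)\rho^{1/2}}_2^2$ cross.

\begin{lemma}\label{lem:cross}
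If $(B_\alpha)$ is $\delta$-bounded, then for all matrices $K$ and $X_\gamma$,
\[
\sum_\alpha\Big\lVert\sum_\gamma B_\gamma KB_\alpha X_\gamma\Big\rVert_2^2\le\delta^4\norm K^2\sum_\gamma\norm{X_\gamma}_2^2 .
\]
\end{lemma}

\begin{proof}
We may argue column by column and replace the $X_\gamma$ by vectors $x_\gamma$. Let $T_a=\sum_\gamma x_\gamma e_a^*B_\gamma$, where $(e_a)$ is the standard basis. The $a$-th coordinate of $\sum_\gamma B_\gamma KB_\alpha x_\gamma$ is $\tr B_\alpha T_aK$. By \eqref{eq:bounded}, the left hand side is at most $\delta^2\norm K^2\sum_a\norm{T_a}_2^2$. By \eqref{eq:dual},
\[
\sum_a\norm{T_a}_2^2=\sum_b\Big\lVert\sum_\gamma x_\gamma(b)B_\gamma\Big\rVert_2^2\le\delta^2\sum_\gamma|x_\gamma|^2.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:response}
Let $(B_\alpha)$ be $\delta$-bounded with covariance map $S_0$. Let $S=S_0+\delta^2\id$ and $M=M(B,S)$. For $K\in\{M,M^*\}$,
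\[
\sum_\alpha\norm{S(KB_\alpha K)\rho^{1/2}}_2^2\le4\delta^2\tr\rho S_0(K^*K)\le4\delta^2\tr\rho .
\]
\end{lemma}

\begin{proof}
Apply Lemma \ref{lem:cross} with $X_\gamma=KB_\gamma\rho^{1/2}$. Since $\norm K\le\delta^{-1}$, it gives
\[
\sum_\alpha\norm{S_0(KB_\alpha K)\rho^{1/2}}_2^2\le\delta^2\tr\rho S_0(K^*K).
\]
By \eqref{eq:delta},
\[
\sum_\alpha\norm{\delta^2KB_\alpha K\rho^{1/2}}_2^2=\delta^4\tr K\rho K^*S_0(K^*K)\le\delta^2\tr\rho S_0(K^*K).
\]
The triangle inequality gives the first bound, and \eqref{eq:ward} gives the second.
\end{proof}

It is the use of \eqref{eq:ward} in the last step that keeps $\sigma$ out of our estimates.

\subsection{The penalty}

For $\beta>0$ and $0<\e\le\beta/2$, define
\[
\psi(y)=e^{\beta y}-\e y,\qquad\Psi(Y)=\tr\psi(Y)\quad\text{for Hermitian }Y.
\]
The linear term ensures that $\Psi(Y)\to\infty$ as $\norm Y\to\infty$. We have $\psi\ge1$ on $[0,\infty)$, $\psi(y)\ge\frac12e^{\beta y}$ on $\R$, and
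\begin{equation}\label{eq:psi}
\psi'\le2\beta\psi,\qquad\psi''=\beta(\psi'+\e).
\end{equation}
In particular $\Psi(Y)$ is at least the number of positive eigenvalues of $Y$, so Lemma \ref{lem:N}(iii) gives
\begin{equation}\label{eq:terminal}
\cN(B-Y,0)\le\cN(B,0)+\Psi(Y).
\end{equation}

\begin{lemma}\label{lem:penalty}
The gradient of $\Psi$ at $Y$ is $\psi'(Y)$. For any matrix $V$, the second derivatives of $\Psi$ at $Y$ in the directions $\re V$ and $\im V$ add up to at most
\[
\frac\beta2\tr\big(\psi'(Y)+\e\big)(V^*V+VV^*).
\]
\end{lemma}

\begin{proof}
The first claim is standard. Let $y_a$ be the eigenvalues of $Y$, and work in an eigenbasis. The second derivative in a Hermitian direction $X$ is
\[
\sum_{a,b}|X_{ab}|^2\int_0^1\psi''(sy_a+(1-s)y_b)\,\dd s\le\sum_{a,b}|X_{ab}|^2\,\frac{\psi''(y_a)+\psi''(y_b)}2=\tr\psi''(Y)X^2,
\]
because $\psi''$ is convex. Now use \eqref{eq:psi} and $(\re V)^2+(\im V)^2=\frac12(V^*V+VV^*)$.
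\end{proof}

\section{Proof of rigidity and the local law}\label{sec:gauss}

In this section $H$ is given by \eqref{eq:model}, and sums over $\alpha$ run from $1$ to $d$.

\subsection{The expected counting function}

\begin{lemma}\label{lem:comparison}
For all $x\in\R$ and $\beta,s>0$,
\[
\E\,\cN(H-x,0)\ge\cN(A_0-x+s+4v+2\beta v^2,\,\Xi)-Ne^{-\beta s}.
\]
\end{lemma}

\begin{proof}
For Hermitian $X$ and $t\in[0,1]$ let
\[
u(t,X)=\E\,\cN\big(X+\sqrt t(H-A_0),0\big).
\]
The function $\cN(\cdot,0)$ is smooth with bounded derivatives. Gaussian integration by parts gives $\partial_tu=\frac12\sum_\alpha\partial_{A_\alpha}^2u$, where $\partial_{A_\alpha}$ is the derivative in $X$ in the direction $A_\alpha$. Put
\[
\Xi_t=t(\Xi+v^2\id),\qquad b(t)=2v\sqrt t+2\beta v^2t,
\]
and consider
\[
F(t,X,Y)=\cN(X-Y+b(t),\Xi_t)-\Psi(Y)-u(t,X)-\e\norm X_2^2-\e C_*t.
\]
The constant $C_*$ will be chosen independently of $\e$. We claim that $F\le0$.

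Since $\cN$ and $u$ are bounded and continuous, $F$ attains its maximum. By \eqref{eq:terminal}, $F\le0$ when $t=0$. It therefore suffices to exclude a maximum at a point $(t,X,Y)$ with $t\in(0,1]$. At such a point let $M=M(X-Y+b(t),\Xi_t)$ and $\rho=\im M$. The gradient in $Y$ vanishes, so \eqref{eq:first} gives
\begin{equation}\label{eq:opt}
\psi'(Y)=\rho/\pi.
\end{equation}

Let $V_\alpha=\Xi_t(MA_\alpha M)$. We apply Lemma \ref{lem:response} with $B_\alpha=\sqrt tA_\alpha$ and $\delta=\sqrt t\,v$, and divide by $t$. Since $V_\alpha^*=\Xi_t(M^*A_\alpha M^*)$, we obtain
\begin{equation}\label{eq:V}
\sum_\alpha\tr\rho(V_\alpha^*V_\alpha+V_\alpha V_\alpha^*)\le8v^2\tr\rho.
\end{equation}

Let $D$ be half the sum of the second derivatives of $F$ in the $2d$ directions
\[
(\dot X,\dot Y)=(A_\alpha,\re V_\alpha)\qquad\text{and}\qquad(\dot X,\dot Y)=(0,\im V_\alpha).
\]
At a maximum $D\le0$. We compute the contribution of $\cN$ by Lemma \ref{lem:cancel}, with $\xi=A_\alpha$ and constant covariance. We bound the contribution of $\Psi$ by Lemma \ref{lem:penalty}, \eqref{eq:opt} and \eqref{eq:V}. This gives
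\begin{equation}\label{eq:D}
D\ge\frac1{2\pi}\im\tr M\Xi(M)-\frac{2\beta v^2}\pi\tr\rho-\partial_tu-\e\sum_\alpha\Big(\frac\beta2\norm{V_\alpha}_2^2+\norm{A_\alpha}_2^2\Big).
\end{equation}
As $\norm M\le\eta^{-1}$, the last sum is bounded independently of $\e,t,X,Y$. We choose $C_*$ so that it is at most $C_*-1$.

On the other hand, $\partial_tF\ge0$ at the maximum. By \eqref{eq:first},
\begin{equation}\label{eq:dt}
\partial_tF=\frac1{2\pi}\im\tr M\Xi(M)+\frac{v^2}\pi\tr\rho\re M-\frac{b'(t)}\pi\tr\rho-\partial_tu-\e C_*.
\end{equation}
We subtract \eqref{eq:D} from \eqref{eq:dt} and use the bound $\norm M\le(v\sqrt t)^{-1}$ from \eqref{eq:delta}:
\[
0\le\partial_tF-D\le\frac{\tr\rho}\pi\Big(\frac v{\sqrt t}+2\beta v^2-b'(t)\Big)-\e=-\e.
\]
This contradiction proves the claim.

Take $t=1$, $X=A_0-x$ and $Y=-s$ in the inequality $F\le0$, and let $\e\to0$. We get
\[
\E\,\cN(H-x,0)\ge\cN(A_0-x+s+2v+2\beta v^2,\,\Xi+v^2\id)-Ne^{-\beta s}.
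\]
Lemma \ref{lem:N}(ii) removes the term $v^2\id$ at the cost of a further shift by $2v$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:count}]
Apply Lemma \ref{lem:comparison} at a point $y$, with $s=r/2$ and $\beta=r/(4v^2)$, and let $\eta\to0$. By Lemma \ref{lem:N}(i),
\[
\E\,n_H(y)\ge N\mu((-\infty,y-4v-r))-Ne^{-r^2/(8v^2)}.
\]
Letting $y\downarrow x$ gives the lower bound. The lower bound for $-H$ at the point $-y$ is equivalent to
\[
\E\,\#\{k:\lambda_k<y\}\le N\mu((-\infty,y+4v+r))+Ne^{-r^2/(8v^2)}.
\]
Letting $y\downarrow x$ gives the upper bound.
\end{proof}

\subsection{Individual eigenvalues}

\begin{proof}[Proof of Theorem \ref{thm:rigidity}]
Let $\ell=\sqrt{2\log2N}$ and $x=\gamma_k+4v+2v\ell$. Theorem \ref{thm:count} with $r=2v\ell$ gives $\E\,n_H(x)\ge k-\frac12$. Since $n_H(x)\le k-1+N\mathbf 1_{\lambda_k\le x}$, it follows that
\begin{equation}\label{eq:small}
\P[\lambda_k\le x]\ge\frac1{2N}=e^{-\ell^2/2}.
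\end{equation}
By Weyl's inequality and \eqref{eq:dual}, $\lambda_k$ is a $v$-Lipschitz function of $(g_\alpha)$. Gaussian concentration gives
\begin{equation}\label{eq:conc}
\P[\pm(\lambda_k-\E\lambda_k)\ge va]\le e^{-a^2/2},\qquad a\ge0.
\end{equation}
Comparing with \eqref{eq:small}, we find $\E\lambda_k\le x+v\ell$. The same argument applies to $-H$, whose classical location with index $N+1-k$ is $-\gamma_k^-$. Hence
\[
\gamma_k^--4v-3v\ell\le\E\lambda_k\le\gamma_k+4v+3v\ell.
\]
By \eqref{eq:conc} and a union bound, $\max_k|\lambda_k-\E\lambda_k|\le v(\ell+t)$ with probability at least $1-e^{-t^2/2}$. On this event Lemma \ref{lem:width} gives
\[
\Delta\le v(4\ell+4+2\pi+t)\le v(6\sqrt{\log2N}+11+t).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:local}]
On the event $\Delta\le\eta_*$ there is a coupling $(\lambda,\gamma)$ of the empirical measure and $\mu$ with $|\lambda-\gamma|\le\eta_*$. This gives the second statement. If $\im z\ge\eta_*$, then $|\gamma-z|\le2|\lambda-z|$, so
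\[
\Big|\frac1{\lambda-z}-\frac1{\gamma-z}\Big|\le\frac{2\eta_*}{|\gamma-z|^2}.
\]
Integrating over the coupling gives the first statement.
\end{proof}

\section{Proof of rigidity for independent sums}\label{sec:sums}

We can no longer use the heat equation or Gaussian concentration. In place of the first, we use the fact that the probability of an event is affine in the law of each summand. In place of the second, we run the maximum principle with a quotient, which gives a tail bound directly.

\begin{lemma}\label{lem:tail}
Let $H$ be as in Theorem \ref{thm:sums}. Suppose that $\eta\le w/N$ and $\cN(A_0-x,\Xi)>k-\frac14$. Then for all $r>0$,
\[
\P[\lambda_k>x+5w+r]\le6N^2e^{-r/(25w)}.
\]
\end{lemma}

\begin{proof}
We may assume that each $H_i$ takes finitely many values. Indeed, its support is compact, and we can replace $H_i$ by its conditional expectation with respect to a finite partition of the support of small mesh. The hypothesis on $w$ is preserved by convexity. As the mesh tends to zero, $H$ and $\Xi$ converge. Thus the hypothesis on $\cN$ holds for fine partitions, and the conclusion passes to the limit by Fatou's lemma.

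\medskip\noindent\emph{Step 1: the comparison function.}
Let $p=(p_1,\dots,p_d)$, where $p_i$ is any probability measure on the support of $H_i$. Let $\E_p$ and $\P_p$ refer to independent summands with these laws, and let $\Xi_p=\sum_i\Xi_{p,i}$ be the resulting covariance map. For an atom $h$ of $p_i$ put $\xi=\xi_{i,h}=h-\E_pH_i$. For a quantity $q$ depending on $(i,h)$ write
\[
\av q=\sum_i\sum_{h:\,p_i(h)>0}p_i(h)\,q_{i,h}.
\]
Thus $\Xi_p(X)=\av{\xi X\xi}$. By the hypothesis on $w$ and Jensen's inequality, the family $(\sqrt{p_i(h)}\,\xi_{i,h})$ is $w$-bounded and $\norm\xi\le\norm\xi_2\le w$, for every $p$. Define
\[
\Theta(p)=\av{\norm\xi_2^2}\le N^2w^2,\qquad\chi(p)=\sqrt{1+\Theta(p)/w^2},\qquad\vartheta=\frac\Theta{w^2+\Theta}.
\]
Set $\beta=(25w)^{-1}$, $\kappa=k-\frac12$ and $\hat\Psi=\Psi+\sqrt\e$. Let
\[
X(p)=\E_pH-x-2w-r,\qquad u(p)=\P_p[\lambda_k>x+5w+r],
\]
and, on the set where the denominator is positive,
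\[
U(p,Y)=\frac{\chi(p)\hat\Psi(Y)}{\cN(X(p)-Y,\,\Xi_p+w^2\id)-\kappa}.
\]
We claim that $u\le U$ when $\e$ is small enough.

Suppose not. The set $\{U\le1\}$ is compact, because on it $\sqrt\e\le\hat\Psi(Y)\le\cN-\kappa\le N$. Hence $u-U$ attains a positive maximum at some $(p,Y)$.

If $\Theta(p)=0$, every $p_i$ is a point mass. Then $u(p)>0$ means that $u(p)=1$ and that the $k$-th eigenvalue of $X(p)$ exceeds $3w$. Lemma \ref{lem:N} and \eqref{eq:terminal} give
\[
\cN(X(p)-Y,w^2\id)\le\cN(X(p)-2w,0)+\Psi(Y)\le k-1+\frac{N\eta}{\pi w}+\Psi(Y)\le\kappa+\Psi(Y).
\]
Thus $U\ge1=u$, which is impossible. So $\vartheta>0$ at the maximum.

Let $S=\Xi_p+w^2\id$, $M=M(X(p)-Y,S)$, $\rho=\im M$ and $\hat\rho=\rho/(\pi(\cN-\kappa))$. The gradient of $U$ in $Y$ vanishes. By \eqref{eq:first} and \eqref{eq:psi},
\begin{equation}\label{eq:opt2}
\psi'(Y)/\hat\Psi(Y)=\hat\rho,\qquad\tr\hat\rho\le2\beta.
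\end{equation}

\medskip\noindent\emph{Step 2: the test curves.}
Fix $i$ and an atom $h$ of $p_i$. Replace $p_i$ by $(1-s)p_i+s\delta_h$, which is a probability measure for all small $s$ of either sign. Along this curve $u$ is affine, $X$ moves by $s\xi$, and $\Xi_{p,i}$ becomes the map $Z\mapsto(1-s)\Xi_{p,i}(Z)+s(1-s)\xi Z\xi$. Therefore
\begin{equation}\label{eq:Sdot}
\dot S(Z)=\xi Z\xi-\Xi_{p,i}(Z),\qquad\ddot S(Z)=-2\xi Z\xi,\qquad\Theta''=-2\norm\xi_2^2.
\end{equation}
Put $V=S(M\xi M)-\dot S(M)$. On the \emph{first curve} we move $p_i$ as above and replace $Y$ by $Y+s\re V$. On the \emph{second curve} we keep $p$ fixed and replace $Y$ by $Y+s\im V$. Subscripts $1$ and $2$ refer to these curves. Since $u-U$ is maximal and $u''=0$ on both,
\begin{equation}\label{eq:convex}
\av{U_1''+U_2''}\ge0.
\end{equation}

On either curve let $a=\chi'/\chi$, $b=\Psi'/\hat\Psi$ and $c=\cN'/(\cN-\kappa)$. Direct differentiation gives
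\[
\frac{U''}U=\frac{\Theta''}{2(w^2+\Theta)}+\frac{\Psi''}{\hat\Psi}-\frac{\cN''}{\cN-\kappa}-a^2+2a(b-c)+2c(c-b).
\]
On the second curve $a=0$, and $b=c$ by \eqref{eq:opt2}, so the last three terms vanish. On the first curve they add up to at most $(c-b)^2+2c(c-b)\le4(c-b)^2+b^2$. Using \eqref{eq:Sdot}, we obtain
\begin{equation}\label{eq:main}
\frac{\av{U_1''+U_2''}}U\le-\vartheta+\frac{\av{\Psi_1''+\Psi_2''}}{\hat\Psi}-\frac{\av{\cN_1''+\cN_2''}}{\cN-\kappa}+\av{4(c_1-b_1)^2+b_1^2}.
\end{equation}

\medskip\noindent\emph{Step 3: the estimates.}
Let $K\in\{M,M^*\}$. We have $\norm K\le w^{-1}$ and $\norm{\Xi_p(I)}\le\Theta$. Together with \eqref{eq:ward}, this gives
\begin{equation}\label{eq:theta}
\av{\norm{K\xi\rho^{1/2}}_2^2}=\tr\rho\,\Xi_p(K^*K)\le\min\{1,\Theta/w^2\}\tr\rho\le2\vartheta\tr\rho.
\end{equation}
The matrix $\dot S(K)$ is obtained by centering $\xi K\xi$ with respect to $p_i$, and centering does not increase second moments. Hence
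\begin{equation}\label{eq:SK}
\av{\norm{\dot S(K)\rho^{1/2}}_2^2}\le2w^2\vartheta\tr\rho.
\end{equation}
Lemma \ref{lem:response} and \eqref{eq:theta} give $\av{\norm{S(K\xi K)\rho^{1/2}}_2^2}\le8w^2\vartheta\tr\rho$. By the triangle inequality,
\begin{equation}\label{eq:V2}
\av{\tr\rho V^*V}\le18w^2\vartheta\tr\rho,\qquad\av{\tr\rho VV^*}\le18w^2\vartheta\tr\rho.
\end{equation}
We also have the crude bound $\av{\norm V_2^2}\le C_1\Theta\le C_2\vartheta$, with constants depending only on $N$ and $w$. Lemma \ref{lem:penalty}, \eqref{eq:opt2} and $\hat\Psi\ge\sqrt\e$ now give
\begin{equation}\label{eq:est1}
\frac{\av{\Psi_1''+\Psi_2''}}{\hat\Psi}\le\big(36\beta^2w^2+C_2\beta\sqrt\e\big)\vartheta.
\end{equation}

Next we apply Lemma \ref{lem:cancel}. Its first two terms cancel by \eqref{eq:Sdot}. In the third, the part containing $\Xi_{p,i}$ is linear in $\xi$ and averages to zero. Thus
\[
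\pi\av{\cN_1''+\cN_2''}=-2\re\av{\tr\rho\,\xi M\xi M\xi}.
\]
The trace is at most $w\norm{M^*\xi\rho^{1/2}}_2\norm{M\xi\rho^{1/2}}_2$ in absolute value. By \eqref{eq:theta} and \eqref{eq:opt2},
\begin{equation}\label{eq:est2}
\frac{|\av{\cN_1''+\cN_2''}|}{\cN-\kappa}\le4w\vartheta\tr\hat\rho\le8\beta w\vartheta.
\end{equation}

Finally, \eqref{eq:first} and \eqref{eq:opt2} give
\[
b_1=\re\tr\hat\rho V,\qquad c_1-b_1=-\tr\hat\rho\xi+\re\tr\hat\rho\dot S(M).
\]
We have $\av{(\tr\hat\rho\xi)^2}\le\min\{w^2,\Theta\}\norm{\hat\rho}_2^2\le2w^2\vartheta(\tr\hat\rho)^2$. For the other two traces we use $|\tr\hat\rho Z|^2\le(\tr\hat\rho)\norm{Z\hat\rho^{1/2}}_2^2$ with \eqref{eq:SK} and \eqref{eq:V2}. This gives
\begin{equation}\label{eq:est3}
\av{4(c_1-b_1)^2+b_1^2}\le(32+18)w^2\vartheta(\tr\hat\rho)^2\le200\beta^2w^2\vartheta.
\end{equation}

We insert \eqref{eq:est1}--\eqref{eq:est3} into \eqref{eq:main}. Since $\beta w=1/25$,
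\[
\frac{\av{U_1''+U_2''}}U\le\vartheta\Big(-1+\frac8{25}+\frac{236}{625}+C_2\beta\sqrt\e\Big)<0
\]
for small $\e$. This contradicts \eqref{eq:convex} and proves that $u\le U$.

\medskip\noindent\emph{Step 4: conclusion.}
Let $p$ be the true law of the summands, and let $Y=-r$. Then $X(p)-Y=A_0-x-2w$. By Lemma \ref{lem:N}(ii), the denominator of $U$ is at least $\cN(A_0-x,\Xi)-\kappa>\frac14$. Letting $\e\to0$, we obtain
\[
u(p)\le4\sqrt{1+N^2}\,Ne^{-\beta r}\le6N^2e^{-r/(25w)}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sums}]
Take $x=\gamma_k+w$. Since $n(\gamma_k)\ge k$, Lemma \ref{lem:N}(i) shows that the hypotheses of Lemma \ref{lem:tail} hold for small $\eta$. We apply that lemma to $H$ and to $-H$, for every $k$. With probability at least $1-12N^3e^{-r/(25w)}$,
\[
\gamma_k^--6w-r\le\lambda_k\le\gamma_k+6w+r\qquad\text{for all }k.
\]
As $v\le w$, Lemma \ref{lem:width} gives $\Delta\le(6+2\pi)w+r$ on this event. It remains to choose $r=25w(\log(12N^3)+t)$.
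\end{proof}

\end{document}
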